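# A Polynomial-Time Characterization of Robust Global Stability in Multiclass Queueing Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study when the nominal-load conditions guarantee that a multiclass queueing network is stable under every non-idling policy, for any number of stations and any Markovian routing. The only obstruction is a *strict ratchet*: a list of states in which each station attains its largest total workload only when it is empty. Its existence does not depend on the arrival rates and can be decided in polynomial time.

A network without a strict ratchet is globally stable at all subcritical loads. A network with one is destabilized by a decentralized policy at all loads close to one, provided that each station has a class whose jobs leave after service. Arbitrarily light local traffic supplies such classes. For an arbitrary network, the criterion is therefore necessary and sufficient for global stability that survives local traffic.

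For Markovian networks with such classes we also prove a trichotomy. The worst mean queue length over non-idling policies is of order $(1-\rho)^{-1}$, or is polynomial and at least of order $(1-\rho)^{-2}$, or is infinite near capacity. Linear programming tells which case holds. The criterion also characterizes universal stability of packet networks with prescribed routes.

## 1. Introduction

In a multiclass queueing network, each server divides its effort among several classes of jobs. The network is *globally stable* if it is stable however the servers do this, as long as none of them idles while it has work. Such a network can safely be left to local decisions. The nominal-load conditions, which ask that every station have load $\rho_j<1$, do not guarantee this property [24, 25].

For fluid models with two stations, the missing conditions are known [3, 12]. For more stations there are sufficient conditions and analyses of particular networks, but no general characterization. Zhao, Gurvich and Hasenbein [27] made progress by restricting attention to queue-ratio policies. They obtained sufficient conditions that involve every static-priority policy. They applied these to balanced networks near capacity, where the question is whether the nominal-load conditions suffice however close to one the loads are.

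We answer this question for all non-idling policies, with a necessary and sufficient condition. Fix the routing and the traffic mix, and let the server speeds vary. Call the network *globally stable up to capacity* if its fluid model is globally stable for all speeds that satisfy the nominal-load conditions. Call it *robustly globally stable* if this remains true whenever *local classes* are added. These are streams of jobs that arrive from outside, visit one station once, and leave, as maintenance or paperwork would. An *exit class* is any class whose jobs leave the network after service.

Let $V_j(z)$ be the expected work that the jobs in state $z$ will require from station $j$ before leaving the network. At full load, $V_j$ stays constant in the fluid model while station $j$ is busy, and it rises when the station idles. Suppose there are states $z^1,\dots,z^J$, not all zero, such that station $j$ is empty in $z^j$ and

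$$V_i(z^j)\le V_i(z^i)\quad\text{for all } i,j,$$

with strict inequality whenever station $i$ is occupied in $z^j$. We call such a list a *strict ratchet*. A policy can steer the network toward a slightly enlarged copy of $z^j$. The occupied stations have enough workload to allow this, and station $j$ is starved until its own workload has grown. Doing so for each station in turn enlarges the whole list. Our main theorem says that no other mechanism needs to be considered.

**Theorem 1.** *Consider an open multiclass network with any number of stations.*

1. *It is robustly globally stable if and only if it has no strict ratchet.*
2. *If every station has an exit class, it is globally stable up to capacity if and only if it has no strict ratchet.*
3. *The existence of a strict ratchet does not depend on the arrival rates and can be decided in polynomial time.*

The same criterion governs the stochastic network (Theorems 2 and 3). The destabilizing policy is non-preemptive, and the servers share nothing but a clock. Dropping the word "strict" gives a second criterion, which determines whether all non-idling policies have mean queue lengths of order $(1-\rho)^{-1}$ (Theorem 5).

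For the three networks in [27], the test recovers the known thresholds in a few lines. We also give a three-station network that is globally stable up to capacity and loses this property under arbitrarily light local traffic. Thus the hypothesis in part 2 cannot be dropped.

### 1.1. Literature Review

Fluid stability implies stability of the queueing network [8, 10, 25]. Bertsimas, Gamarnik and Tsitsiklis [3] characterized global fluid stability for two stations by a linear program. Dai and Vande Vate [12] gave explicit conditions for two stations with deterministic routes. Dai, Hasenbein and Vande Vate (DHV) [11] analyzed one three-station network. They showed that neither the static-priority policies nor the test of [3] determine its global stability region. Maxima of linear functions of the queues give sufficient conditions in general [6, 13, 14], and our comparison of workloads descends from that method.

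The closest earlier work on our question is by Humes, Ou and Kumar [21]. Their linear programs certify stability at all loads within capacity and bound the order of the pole of the mean queue length at $\rho=1$. These are sufficient conditions. In [4], the mean queue length of a two-station re-entrant line is bounded by $O((1-\rho^*)^{-2})$, where $\rho^*$ is the largest actual or virtual load. Theorem 5 determines when the worst-case pole is simple, and shows that otherwise its order is at least two.

Gamarnik and Hasenbein [16] destabilize a stochastic network by following a divergent fluid path. They need large-deviation bounds and a decomposition property, which they verify for two stations. Our policy also follows a path, but uses exit classes as a reserve and needs only the strong law of large numbers. Gamarnik and Katz [17] proved that stability under a given priority policy is undecidable for deterministic networks with finite and infinite buffers.

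For packet networks, rings are stable under all greedy protocols [2, 26]. The graphs with this property are known when all paths may be used [1, 2, 18]. For prescribed routes with cyclic dependencies, network calculus provides sufficient conditions [7, 9].

We borrow several ideas. Rearranging queues at constant workload underlies the equivalent workload formulation [20]. A local-traffic assumption appears in [22] for bandwidth-sharing networks. Lemma 3 is a form of the time-stopping argument of [9], Lemma 4 uses the contraction argument of [19], and our algorithm is an instance of facial reduction [5].

**Organization and notation.** Section 2 sets up the model, §3 treats stability and §4 treats mean queue lengths. The theorems are proved in §5 and the supporting lemmas in the appendix. A prime denotes transposition, $e$ is the vector of ones, and $|\cdot|$ is the $\ell^1$ norm. The letter $c$ denotes positive constants that may change from line to line. They depend only on the network and on an upper bound for the server speeds.

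## 2. Mathematical Background

**Network primitives.** There are $J$ stations and $K$ classes. Class $k$ is served at station $s(k)$, and $C$ is the $J\times K$ constituency matrix. The mean service requirements are $m_k>0$, and $M=\operatorname{diag}(m)$. The routing matrix $P$ is substochastic with spectral radius less than one, and $Q=(I-P')^{-1}$. The exogenous arrival rates are $\alpha\ge0$, and we assume $\lambda=Q\alpha>0$. Class $k$ is an exit class if $P_{k\cdot}=0$.

We choose the unit of work at each station so that $CM\lambda=e$. Server $j$ works at speed $1+\varepsilon_j$, so its load is $\rho_j=1/(1+\varepsilon_j)$. The nominal-load conditions say that $\varepsilon>0$.

Let $A(t)$ count exogenous arrivals. Let $S_k(n)$ be the sum of the first $n$ service requirements of class $k$, which are positive. Let $\Phi^k(n)$ count the destinations of the first $n$ jobs completed in class $k$. We assume only that, almost surely,

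$$A(t)/t\to\alpha,\qquad S_k(n)/n\to m_k,\qquad \Phi^k(n)/n\to P_{k\cdot}'.$$

The network is *Markovian* if arrivals are Poisson, requirements are exponential, routing is Bernoulli, and all of these are independent.

**Policies and total workload.** Jobs within a class are served in order. Let $T_k(t)$ be the work given to class $k$ by time $t$, let $D_k(t)$ be its number of completions, and let $Z_k(t)$ be its queue length. Station $j$ is *empty* in a state $z\in\mathbb R_+^K$ if $(Cz)_j=0$, and *occupied* otherwise. The unused capacity is $Y(t)=(e+\varepsilon)t-CT(t)$. A policy is *non-idling* if $Y_j$ increases only while station $j$ is empty.

Put $B=CMQ$. The total workload is $V=BZ$, and $|Bz|$ is comparable to $|z|$ on $\mathbb R^K_+$. With $\xi(t)=A(t)-\alpha t+\sum_k\big(\Phi^k(D_k(t))-D_k(t)P_{k\cdot}'\big)$, we have

$$Z(t)=Z(0)+\alpha t-(I-P')D(t)+\xi(t),\tag{2.1}$$

$$V(t)=V(0)-\varepsilon t+Y(t)+B\xi(t)+C\big(T(t)-MD(t)\big).\tag{2.2}$$

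The last two terms of (2.2) are bounded in norm by $c\,\eta(t)$, where

$$\eta(t)=1+\sup_{s\le t}|A(s)-\alpha s|+\sum_k\max_{n\le D_k(t)+1}\Big(|S_k(n)-nm_k|+|\Phi^k(n)-nP_{k\cdot}'|\Big).$$

Note that $S_k(D_k(t))\le(1+\varepsilon_{s(k)})t$. The strong laws therefore give, for each $\delta>0$, an almost surely finite $R_\delta$ such that

$$\eta(t)\le R_\delta+\delta t\quad\text{for all }t\ge0,\text{ all policies and all initial states.}\tag{2.3}$$

**Fluid model.** A fluid solution satisfies $\bar Z(t)=\bar Z(0)+\alpha t-(I-P')M^{-1}\bar T(t)\ge0$. Here $\bar T$ and $\bar Y(t)=(e+\varepsilon)t-C\bar T(t)$ are nondecreasing and start at zero, and $\bar Y_j$ increases only when station $j$ is empty. The fluid model is *globally stable* if there is $t_0$ such that every solution vanishes for $t\ge t_0|\bar Z(0)|$.

**Definition 1 (Ratchet).** A *ratchet* is a list $z^1,\dots,z^J\in\mathbb R^K_+$, not all zero, such that

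$$(Cz^j)_j=0,\qquad (Bz^j)_i\le w_i:=(Bz^i)_i\qquad\text{for all }i,j.\tag{2.4}$$

It is *strict* if $(Bz^j)_i<w_i$ whenever $(Cz^j)_i>0$.

Every station that is occupied in some $z^j$ has $w_i>0$. The definition is unaffected by positive scaling of the rows of $B$, so it depends neither on our choice of units nor on $\alpha$.

**Lemma 1.** *Setting the exit-class coordinates of a ratchet to zero gives a ratchet with the same $w$, and preserves strictness. In particular, adding local classes changes neither the existence of a ratchet nor that of a strict ratchet.*

## 3. Robust Global Stability

Theorem 1 is assembled from the next three results.

**Theorem 2 (Sufficiency).** *Suppose that there is no strict ratchet and that $\rho<e$. Then:*

1. *the fluid model is globally stable;*
2. *$Z(t)/t\to0$ almost surely under every non-idling policy;*
3. *if the network is Markovian, $\sup_t\mathbb E|Z(t)|^2<\infty$ under every non-anticipating non-idling policy and from every initial state.*

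**Theorem 3 (Necessity).** *Suppose that every station has an exit class and that there is a strict ratchet. There are $\rho_0<1$ and $a>0$ with the following property. For each $\rho\in[\rho_0,1)^J$ and each $n\ge1$, there are an initial state of size $O(n)$ and a non-preemptive non-idling policy such that*

$$\mathbb P\big(|Z(t)|\ge a(n+t)\text{ for all }t\ge0\big)\to1\qquad(n\to\infty).$$

*Under this policy each server uses only the time, its own queues and its own service history.*

**Theorem 4 (Certification).** *For rational $m$ and $P$, the existence of a ratchet is decided by one linear program. The existence of a strict ratchet is decided by $O(J^4)$ linear programs. Each has $JK$ variables and polynomial size.*

**Remark 1 (Stationary policies).** In a countable Markov decision process, memoryless deterministic strategies come arbitrarily close to the largest probability of visiting every state only finitely often [23]. In a uniformized Markovian network, the policy of Theorem 3 is a randomized history-dependent strategy. Hence some stationary deterministic non-idling policy, possibly preemptive and centralized, also has $|Z(t)|\to\infty$ with positive probability.

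The next result relates ratchets to the framework of [27]. A *ratio matrix* is a nonnegative $K\times J$ matrix $\Delta$ with $CM\Delta=I$, and its reflection matrix is $(B\Delta)^{-1}$. A P-matrix is a square matrix with positive principal minors.

**Proposition 1.** *$B\Delta$ is a P-matrix for every ratio matrix $\Delta$ if and only if no ratchet consists of just two distinct states.*

Thus the P-matrix property of the reflection matrices sees exactly the two-state obstructions. With two stations there are no others. With three there are, as Example 2 shows.

### 3.1. Example 1: Two-Station Networks

Put $g_1=\max_{s(k)=2}B_{1k}/B_{2k}$ and $g_2=\max_{s(k)=1}B_{2k}/B_{1k}$. A ratchet has $w_1\le g_1w_2$ and $w_2\le g_2w_1$, and both inequalities are strict for a strict ratchet. Conversely, one can take $z^1$ and $z^2$ concentrated on the maximizing classes. So a ratchet exists if and only if $g_1g_2\ge1$, and a strict one if and only if $g_1g_2>1$.

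The balanced Lu–Kumar network has route $1,2,2,1$ and $m_1+m_4=m_2+m_3=1$. Here $g_1=m_4/m_3$ and $g_2=1$, so robust global stability is equivalent to $m_2+m_4\le1$.

The balanced push-started network has route $1,2,1,1,2$ and $m_1+m_3+m_4=m_2+m_5=1$. Here $g_1=m_3+m_4$ and $g_2=\max(1,m_5/m_4)$, so the condition is $m_3m_5\le m_2m_4$. Both conditions are those of [27], with equality now included.

### 3.2. Example 2: The DHV Network

The route is $1,2,3,1,2,3$, with $m_1+m_4=m_2+m_5=m_3+m_6=1$. Then

$$B=\begin{pmatrix}1&m_4&m_4&m_4&0&0\\1&1&m_5&m_5&m_5&0\\1&1&1&m_6&m_6&m_6\end{pmatrix}.$$

When station 1, 2 or 3 is empty we have, respectively,

$$V_1\le m_4V_3,\qquad V_2\le\max(1,m_5/m_4)V_1,\qquad V_3\le\max(1,m_6/m_5)V_2.$$

The product of the three coefficients is $\max(m_4,m_5,m_6,m_4m_6/m_5)$. A ratchet therefore requires $m_4m_6\ge m_5$. In the case of equality, $w$ satisfies all three bounds with equality. Strictness would then force stations 3 and 2, in turn, to be empty in $z^1$, which is impossible.

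Conversely, let $z^1$ have one job in class 3, let $z^2$ have $u$ jobs in class 1, and let $z^3$ have $u'$ jobs in class 5. This is a ratchet if $m_5/m_6\le m_5u'\le u\le m_4$. It is strict if these inequalities are strict.

Hence the network is robustly globally stable if and only if $m_2+m_4m_6\le1$. This is the threshold found in [11] with a centralized policy. By Theorem 3, once local traffic is present, a common clock is all the coordination needed to cause instability beyond it.

### 3.3. Example 3: Sensitivity to Local Traffic

Take two routes, $1,2,1$ and $1,3,1$. Along each, let the service requirements be $1,1,2$, without normalization.

This network is globally stable up to capacity, because $V_1$ is a Lyapunov function. It decreases at a constant rate while station 1 is occupied. At a regular time when station 1 is empty, stations 2 and 3 receive fluid at the exogenous rates. Then $V_1$ decreases at a rate bounded away from zero unless they are empty too.

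Nevertheless there is a strict ratchet. Let $z^2$ and $z^3$ have one job at the start of the first and second route, respectively. Let $z^1$ have $7/8$ of a job at each of stations 2 and 3. The workload vectors of $z^1,z^2,z^3$ are $(7/2,7/8,7/8)$, $(3,1,0)$ and $(3,0,1)$. Adding local traffic at stations 2 and 3, however light, therefore destroys global stability near capacity.

### 3.4. Example 4: Packet Networks with Prescribed Routes

Let $\mathcal R$ be a finite set of routes, each a sequence of distinct links. In each time slot, every link with a nonempty queue forwards one packet of its choice. A $(b,\rho)$-adversary injects packets on routes in $\mathcal R$. In any interval of length $t$, it injects at most $\rho t+b$ packets that need any given link. We call $\mathcal R$ *universally stable* if the queues stay bounded for every forwarding rule and every adversary with $\rho<1$.

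The associated multiclass network has links as stations, pairs (route, position) as classes, and $m=e$. Let $\Gamma$ be the digraph on the links that has an arc $i\to j$ when $j$ immediately follows $i$ on some route.

**Corollary 1.** *Suppose that $\mathcal R$ contains all one-link routes.*

1. *$\mathcal R$ is universally stable if and only if the associated network has no strict ratchet. In particular, this is decidable in polynomial time.*
2. *If every arc of $\Gamma$ is also a route, then $\mathcal R$ is universally stable if and only if every strong component of $\Gamma$ is a single vertex or a directed cycle.*

## 4. Robust Performance

In this section the network is Markovian and all stations have the same load $\rho\in[1/2,1)$. The *mean queue length* of a policy is $\limsup_{t}t^{-1}\int_0^t\mathbb E|Z(s)|\,ds$. Let $Z^*(\rho)$ be its supremum over initial states and non-anticipating non-idling policies.

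**Theorem 5.** *Suppose that every station has an exit class. There are constants $c_1,c_2>0$, depending only on the network, for which the following hold.*

1. *If there is no ratchet, every non-anticipating non-idling policy has mean queue length between $c_1/(1-\rho)$ and $c_2/(1-\rho)$.*
2. *If there is a ratchet but no strict ratchet, then*
$$c_1(1-\rho)^{-2}\le Z^*(\rho)\le c_2(1-\rho)^{-2J^2}.$$
3. *If there is a strict ratchet, then $Z^*(\rho)=\infty$ for all $\rho$ close to one.*

*Part 1 and the upper bound in part 2 do not need exit classes.*

In the second case, random fluctuations take the place of strictness. With queues of size $n$, the workloads drift apart by about $\sqrt n$ in a time of order $n$. A policy can then starve the station that has fallen furthest behind until it catches up. This gain exceeds the drainage, which is of order $(1-\rho)n$, until $n$ reaches the order $(1-\rho)^{-2}$.

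**Example.** The Rybko–Stolyar network with equal mean service times has $g_1=g_2=1$, so it falls in the second case. So does a unidirectional ring with equal mean service times that carries all one-link and two-link routes; see the proof of Corollary 1. These networks are stable under every non-idling policy, yet some such policy has mean queue length at least of order $(1-\rho)^{-2}$.

## 5. Proofs of Theorems

### 5.1. Sufficiency

For $\theta\ge0$, let $\Lambda(\theta)$ be the supremum of $\max_j(Bz^j)_j$ over all $z^1,\dots,z^J\ge0$ that satisfy

$$(Cz^j)_j=0,\qquad (Bz^j)_i+\theta(Cz^j)_i\le(Bz^i)_i+1\qquad\text{for all }i,j.\tag{5.1}$$

**Lemma 2.** *If there is no strict ratchet, then $\Lambda(\theta)\le c\,\theta^{-J(J-1)}$ for $0<\theta\le1$. If there is no ratchet, then $\Lambda(\theta)\le\Lambda(0)<\infty$.*

The next lemma is deterministic and supplies all of our upper bounds.

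**Lemma 3.** *Let $\varepsilon_*,L,b,t>0$. Suppose that $\Lambda:=\Lambda\big(\varepsilon_*/(2L+\varepsilon_*)\big)$ is finite, and put*

$$\delta=\frac{\varepsilon_*}{6\Lambda+14},\qquad\beta(r)=b+\delta(t-r).$$

*Let $Z:(-\infty,t]\to\mathbb R_+^K$ vanish at negative times, and let $V=BZ$. Suppose that for all $j$ and $r<s\le t$:*

- *(A1) if station $j$ is occupied throughout $(r,s]$, then $V_j(s)\le V_j(r)-\varepsilon_*(s-r)+\beta(r)$;*
- *(A2) each of $V_j$ and $(CZ)_j$ increases by at most $L(s-r)+\beta(r)$ from time $r$ to time $s$.*

*Then $V_j(t)\le3(\Lambda+1)b$ for all $j$.*

**Proof of Theorem 2.** Take $\varepsilon_*=\min_j\varepsilon_j$, and take $L$ large in terms of the network and the largest speed. Extend all paths by zero to negative times. By Lemma 2, $\Lambda<\infty$.

*Part 1.* Fluid solutions are Lipschitz and satisfy $\bar V(t)=\bar V(0)-\varepsilon t+\bar Y(t)$. So (A1) and (A2) hold with no error term, apart from the jump at time zero. If $\delta t\ge c|\bar Z(0)|$, this jump is covered by $\beta$ for every $b>0$. Lemma 3 then gives $\bar Z(t)=0$.

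*Part 2.* By (2.1) and (2.2), conditions (A1) and (A2) hold with $b=c(\eta(t)+|Z(0)|)$. Hence $|Z(t)|\le c(\Lambda+1)(\eta(t)+|Z(0)|)$, which is $o(t)$ by (2.3).

*Part 3.* The process $Z$ is the sum of $Z(0)$, a Lipschitz drift, and a martingale $N$ with bounded jumps and bounded jump rates. Moreover,

$$V(t)=V(0)-\varepsilon t+Y(t)+BN(t).\tag{5.2}$$

Let $\delta'\le1$ be a small constant multiple of $\delta$, and put

$$b_0=\sup_{u\le t}\big(|N(t)-N(u)|-\delta'(t-u)\big).$$

For $r<s\le t$ we have $|N(s)-N(r)|\le2b_0+2\delta'(t-r)$. Therefore (A1) and (A2) hold with $b=1+cb_0$ as soon as $\delta t\ge c|Z(0)|$.

Let $t_i=2^i/\delta'^2$ and $X_i=\sup_{t-t_i\le u\le t}|N(t)-N(u)|$. The Burkholder–Davis–Gundy inequality gives $\mathbb EX_i^p\le c\,t_i^{p/2}$ for $p=2,6$. Since $((x-y)^+)^2\le x^6/y^4$ for $x\ge0$ and $y>0$,

$$\mathbb Eb_0^2\le\mathbb EX_0^2+\sum_{i\ge1}\frac{\mathbb EX_i^6}{(\delta't_{i-1})^4}\le\frac c{\delta^2}.$$

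Lemma 3 now yields

$$\limsup_{t\to\infty}\mathbb E|Z(t)|^2\le c\,(\Lambda+1)^4/\varepsilon_*^2.\tag{5.3}$$

On bounded time intervals, $|Z|$ is at most $|Z(0)|$ plus the number of Poisson arrivals. ∎

### 5.2. Necessity

In this subsection and in the lower bound of Theorem 5(2), we assume $\varepsilon\le e$. Choose an exit class $k_j$ at each station $j$ and call it the *reserve*. Call all other classes *transit classes*. Let $\hat Z$ be $Z$ with the reserve coordinates set to zero. Then

$$V_j=(B\hat Z)_j+m_{k_j}Z_{k_j}.\tag{5.4}$$

At each station the transit classes satisfy $\sum_lm_l\lambda_l<1$. We can therefore choose $\kappa\in(0,1)$ and positive integers $n_k$ such that, for each transit class $k$,

$$n_k\ge(1+\kappa)\lambda_k\sum_{l\text{ transit},\ s(l)=s(k)}m_ln_l.\tag{5.5}$$

Indeed, $n_k=\lceil p\lambda_k\rceil$ works for large $p$ and small $\kappa$. Each server keeps a cyclic list in which each of its transit classes $k$ appears $n_k$ times.

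A *plan* is a Lipschitz path $x(t)\in\mathbb R_+^K$ that vanishes on the reserves and satisfies $|(Q\dot x)_k|\le\kappa\lambda_k$ for all $k$. Its *quota* is

$$D^x(t)=\lambda t+Q\big(x(0)-x(t)\big).$$

Each coordinate $D_k^x$ is nondecreasing, with slope at most $(1+\kappa)\lambda_k$. A transit class $k$ is *due* at time $t$ if $Z_k(t)>0$ and $D_k(t)<D_k^x(t)$.

Under the *tracking policy*, a free server at an occupied station starts one job according to the first rule that applies.

1. If some class is due, advance along the list to the next entry whose class is due, and serve that class.
2. If the reserve is nonempty, serve it.
3. Serve the nonempty class with the smallest index.

This policy is non-idling and non-preemptive, and it uses only the information allowed in Theorem 3. Define

$$\eta_x(t)=\eta(t)+|\hat Z(0)-x(0)|,$$

$$v_j(t)=\max\Big\{V_j(0)-\varepsilon_jt,\ \max_{s\le t}\big[(Bx(s))_j-\varepsilon_j(t-s)\big]\Big\}.$$

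**Lemma 4.** *There is a constant $c_0$, depending only on the network, such that the following hold on every sample path of the tracking policy.*

- *(a) If $x(t)=0$, then $|\hat Z(t)|\le c_0\eta_x(t)$.*
- *(b) Suppose that $v_i(t)-(Bx(t))_i>c_0\eta_x(t)$ whenever $t\le H$ and station $i$ is occupied in $x(t)$. Then $V_j(t)\ge v_j(t)-c_0\eta_x(t)$ for all $j$ and all $t\le H$.*

**Proof of Theorem 3.** By Lemma 1, take a strict ratchet that vanishes on the reserves. Choose $\sigma\in(0,1)$ such that $(Bz^j)_i\le\sigma w_i$ whenever station $i$ is occupied in $z^j$. Choose $\gamma\in(1,1/\sigma)$, and choose $\ell$ with $Qz^j\le\ell\kappa\lambda$ for all $j$.

The plan starts at zero and runs in rounds $p=0,1,\dots$. In round $p$, for $j=1,\dots,J$ in turn, it moves linearly from $0$ to $n\gamma^pz^j$ and back. Each leg takes time $\ell n\gamma^p$. Round $p$ therefore ends before time $\ell'n\gamma^p$, where $\ell'=2J\ell\gamma/(\gamma-1)$.

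Start the network with $\lceil nw_j/m_{k_j}\rceil$ jobs in reserve $k_j$ and no other jobs, so that $\eta_x=\eta$. Put $\mu=(1/\gamma-\sigma)/2>0$. Choose $\rho_0\ge1/2$ so that $\rho_i\ge\rho_0$ implies $\varepsilon_i\ell'\le\mu w_i$ whenever $w_i>0$.

Let $t$ lie in round $p$, and let $w_i>0$. The plan visited $n\gamma^{p-1}z^i$ in the previous round; for $p=0$ we use the initial state instead. Hence

$$v_i(t)\ge n\gamma^{p-1}w_i-\varepsilon_i\ell'n\gamma^p\ge n\gamma^p(\sigma+\mu)w_i.$$

If station $i$ is occupied in $x(t)$, then $w_i>0$ and $(Bx(t))_i\le n\gamma^p\sigma w_i$. Also $n+t\le(1+\ell')n\gamma^p$. So there is a constant $a'>0$ such that $v_i(t)\ge a'(n+t)$ whenever $w_i>0$, and

$$v_i(t)-(Bx(t))_i\ge a'(n+t)\quad\text{whenever station $i$ is occupied in }x(t).$$

By (2.3), the event that $c_0\eta(t)\le a'(n+t)/2$ for all $t$ has probability tending to one as $n\to\infty$. On this event, Lemma 4(b) gives $V_i(t)\ge a'(n+t)/2$ for all $t$ and all $i$ with $w_i>0$. ∎

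### 5.3. The Characterization

**Proof of Theorem 4.** The constraints (2.4), together with nonnegativity, define a polyhedral cone $\mathcal K$. Its nonzero elements are the ratchets, so one linear program tests for them.

For $i\ne j$, call $(Bz^i)_i-(Bz^j)_i$ the slack of the pair $(i,j)$. Repeat the following step as long as possible. Find an unmarked pair whose slack vanishes on all of $\mathcal K$, mark it, and add the constraint $(Cz^j)_i=0$ to $\mathcal K$. There are at most $J^2$ steps, and each takes at most $J^2$ linear programs. By induction, every strict ratchet remains in $\mathcal K$.

If the final cone is $\{0\}$, there is no strict ratchet. Otherwise, take a nonzero element and add to it, for each unmarked pair, an element with positive slack for that pair. In the sum, every pair has either positive slack or $(Cz^j)_i=0$. The sum is thus a strict ratchet. ∎

**Proof of Theorem 1.** If there is no strict ratchet, then by Lemma 1 there is none after local classes are added. Theorem 2 gives sufficiency in parts 1 and 2.

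Suppose that there is a strict ratchet and that every station has an exit class. For loads near one, Theorem 3 provides a sample path on which the strong laws hold and $|Z(t)|\ge at$. Along a subsequence, $Z(rt)/r$ converges to a fluid solution as $r\to\infty$, by the standard argument of [8, 10]. This solution starts at zero and satisfies $|\bar Z(t)|\ge at$. So the fluid model is not globally stable, which proves part 2.

For necessity in part 1, first add a local class with any positive rate at each station. Part 3 follows from Theorem 4 and the remark after Definition 1. ∎

**Proof of Proposition 1.** A square matrix $G$ fails to be a P-matrix if and only if some $u\ne0$ has $u_j(Gu)_j\le0$ for all $j$ [15].

Given such a $u$ for $G=B\Delta$, put $z=\Delta u^+$ and $\tilde z=\Delta u^-$. A station occupied in one of these states is empty in the other, and its workload is at least as large in the other. For each $j$, let $z^j$ be a state among the two that maximizes the workload of station $j$ and is empty at $j$. This is a ratchet. It uses both states, since no nonzero state is empty at every station.

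Conversely, let a ratchet consist of two states $z$ and $\tilde z$. Each station is empty in at least one of them. So a single ratio matrix $\Delta$ satisfies both $z=\Delta CMz$ and $\tilde z=\Delta CM\tilde z$. The vector $u=CM(z-\tilde z)$ is nonzero, and (2.4) gives $u_j(B\Delta u)_j\le0$ for all $j$. ∎

**Proof of Corollary 1.** *Part 1.* Here $V_j$ counts the packets that still need link $j$. Conditions (A1) and (A2) hold with $\varepsilon_*=1-\rho$ and a constant error term. If there is no strict ratchet, Lemma 3 therefore bounds the queues.

Conversely, choose positive route rates $\alpha$ that give every link load one. This is possible because of the one-link routes, which we take as the reserves. Inject $\lfloor\rho\alpha_kt\rfloor$ packets on route $k$ by slot $t$. After a change of time scale, Theorem 3 applies with deterministic primitives. Its policy starts services only at integer slots, and its initial state can be injected as one burst. For large $n$ the queues are unbounded.

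*Part 2.* Let $H$ be a strong component of $\Gamma$ with more than one vertex. The Perron–Frobenius theorem gives $u>0$ and $\gamma\ge1$ with $\sum_{i\in H:\,i\to j}u_i=\gamma u_j$ for $j\in H$. Moreover, $\gamma>1$ unless $H$ is a cycle. For $j\in H$, let $z^j$ have $u_i$ packets at the start of route $(i,j)$, for each arc $i\to j$ in $H$. Let $z^j=0$ for $j\notin H$. Then $w_j=\gamma u_j$ on $H$, and an occupied link $i$ has workload $u_i$. This is a ratchet, and it is strict if $\gamma>1$.

Now suppose that every component is a vertex or a cycle, and that a strict ratchet exists. Among the components containing a link that is occupied in some $z^j$, let $H$ be one with no other upstream of it. In the states of the ratchet, every packet that needs a link of $H$ is then already in $H$.

Choose $i\in H$ and a state $z$ of the ratchet that jointly maximize $(Bz)_i$. The maximum is positive, and by strictness $i$ is empty in $z$. If $H$ is a single vertex, this is a contradiction. If $H$ is a cycle, every packet that needs $i$ also needs its predecessor. So the predecessor attains the maximum as well, and is empty in $z$. Continuing around the cycle shows that all of $H$ is empty in $z$, again a contradiction. ∎

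### 5.4. Mean Queue Lengths

Here $\varepsilon$ denotes the common value of the $\varepsilon_j$. It is comparable to $1-\rho$.

**Lemma 5.** *Suppose that the network is Markovian, has an exit class at every station, and has a ratchet. There are constants $h\ge1$ and $n_0\ge1$ with the following property. If $n\ge n_0$, $\varepsilon\le1/(h\sqrt n)$ and $|Z(0)|\le n$, then some non-anticipating non-idling policy satisfies*

$$\mathbb P\big(|Y(hn)|\ge\sqrt n\big)\ge1/2.$$

**Proof of Theorem 5.** The upper bounds follow from (5.3) and Lemma 2, because $2J(J-1)+1\le2J^2$. Part 3 follows from Theorem 3.

For the lower bound in part 1, apply Dynkin's formula to $V_1^2$ and keep only the arrival jumps in the quadratic variation:

$$\mathbb EV_1(t)^2-V_1(0)^2\ge t\sum_k\alpha_kB_{1k}^2-2\varepsilon\int_0^t\mathbb EV_1(s)\,ds.$$

The sum is positive because $B\alpha=e$. The left side is bounded by Theorem 2. Dividing by $t$ shows that the mean queue length is at least $c/\varepsilon$. This argument uses only the absence of a strict ratchet, so in part 2 it suffices to consider small $\varepsilon$.

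Put $n=(4Jh\varepsilon)^{-2}$, and divide time into blocks of length $hn$. In a block that starts with $|Z|\le n$, use the policy of Lemma 5. In any other block, use a fixed non-idling policy.

By (5.2) and Theorem 2, $\mathbb E|Y(t)|/t\to J\varepsilon$. Each block of the first kind contributes at least $\sqrt n/2$ to $|Y|$ in expectation. So the expected fraction of such blocks is asymptotically at most

$$\frac{J\varepsilon hn}{\sqrt n/2}=\frac12.$$

Departures occur at a bounded rate. In each of the other blocks, the conditional mean of $|Z|$ therefore stays above $n/2$ for a time at least $cn$. The mean queue length is thus at least a constant multiple of $n$, which is of order $\varepsilon^{-2}$. ∎

## 6. Summary

Whether the nominal-load conditions make every non-idling policy stable, robustly to local traffic, is decided by comparing $J$ workload vectors. The comparison is exact for any number of stations and takes polynomial time. When every station has an exit class, it applies to the network itself. Its non-strict form then decides whether all non-idling policies have mean queue lengths of order $(1-\rho)^{-1}$.

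Our results do not locate the load at which a network with a strict ratchet loses global stability. They also do not characterize networks that, like Example 3, are stable up to capacity only in the absence of local traffic. Finally, the exact exponent in the second case of Theorem 5 remains open.

## Appendix A. Proofs of Supporting Lemmas

**Proof of Lemma 1.** Jobs of an exit class at station $i$ contribute only to coordinate $i$ of the workload, and $z^i$ contains none of them. Deleting them therefore leaves $w\ne0$ unchanged. It can only lower the left sides in (2.4) and shrink the sets of occupied stations. Local classes are exit classes that no other class feeds, so adding them leaves the other columns of $B$ unchanged up to row scaling. The second claim follows. ∎

**Proof of Lemma 2.** The polyhedron (5.1) contains zero. Its recession cone is obtained by deleting the constant $1$. A nonzero element of this cone is a ratchet, and is a strict ratchet if $\theta>0$. So the polyhedron is bounded for $\theta>0$ in the first case, and for $\theta=0$ in the second. Clearly $\Lambda$ is nonincreasing.

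The supremum is attained at a vertex. By Cramer's rule, the coordinates of a vertex are ratios of polynomials in $\theta$, drawn from a finite list. Only the $J(J-1)$ constraints with $i\ne j$ need to involve $\theta$, so the denominators have degree at most $J(J-1)$. A nonzero polynomial of at most this degree has absolute value at least $c\,\theta^{J(J-1)}$ for small $\theta>0$. The numerators are bounded. Monotonicity extends the resulting bound to all $\theta\in(0,1]$. ∎

**Proof of Lemma 3.** Let $\theta=\varepsilon_*/(2L+\varepsilon_*)$ and $g(\tau)=\sup_{s\le\tau}\max_jV_j(s)/\beta(s)$. We first show that

$$g(\tau)\le3\Lambda+5\quad\Longrightarrow\quad g(\tau)\le3\Lambda+3.\tag{A.1}$$

Assume the left side. Let $w_i$ be the supremum of $V_i(u)/\beta(u)$ over the times $u\le\tau$ at which station $i$ is empty.

Suppose that station $i$ is occupied at a time $s\le\tau$. Let $r$ be the supremum of the earlier times at which it is empty. Applying (A2) from such times, and letting them tend to $r$, gives

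$$V_i(r)\le(w_i+1)\beta(r),\qquad(CZ(s))_i\le L(s-r)+\beta(r).$$

Combine these with (A1) and $\beta(r)=\beta(s)+\delta(s-r)$ to get

$$V_i(s)+\theta(CZ(s))_i\le(w_i+3)\beta(s)+\big[\delta(w_i+2)+\theta(L+\delta)-\varepsilon_*\big](s-r).$$

Each of the two positive terms in the bracket is at most $\varepsilon_*/2$. Therefore

$$V_i(s)+\theta(CZ(s))_i\le(w_i+3)\beta(s).\tag{A.2}$$

This also holds when station $i$ is empty at time $s$, by the definition of $w_i$.

Let $z^j$ be a limit point of $Z(u)/\beta(u)$ along times at which station $j$ is empty and $V_j(u)/\beta(u)\to w_j$. Then $(Cz^j)_j=0$ and $(Bz^j)_j=w_j$. By (A.2), the states $z^j/3$ satisfy (5.1). Hence $w_j\le3\Lambda$ for all $j$, and (A.2) proves (A.1).

Now choose $h>0$ with $((3\Lambda+4)\delta+L)h\le b$. If $g(\tau)\le3\Lambda+3$, then (A2) gives, for $\tau<s\le\min(\tau+h,t)$,

$$V_j(s)\le(3\Lambda+4)\beta(\tau)+Lh\le(3\Lambda+5)\beta(s).$$

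By (A.1), the bound $g\le3\Lambda+3$ extends to time $\min(\tau+h,t)$. It holds at negative times, so it holds at $t$, where $\beta(t)=b$. ∎

**Proof of Lemma 4.** Let $P_0$ be the restriction of $P$ to the transit classes, and let $g=D-D^x$ on these classes. Reserves feed no class. So (2.1) gives, on the transit coordinates,

$$\hat Z-x=-(I-P_0')g+\zeta,\qquad|\zeta(t)|\le\eta_x(t).\tag{A.3}$$

Fix $t$, and abbreviate $\eta_x(t)$ to $\eta$. Every job started by time $t$ has service requirement at most $c\eta$.

*Step 1: a class that is due keeps up with its quota.* Suppose that $k$ is due throughout $(r,s]$, where $s\le t$. Put $d=D_k(s)-D_k(r)$. During this interval the server is busy, every job is started by rule 1, and no entry of $k$ on the list is skipped.

At most $d+1$ jobs of class $k$ are started, so the list is traversed at most $(d+1)/n_k+1$ times. Hence at most $n_l((d+1)/n_k+1)$ jobs of each transit class $l$ are started. The server does at least $s-r$ units of work. Allowing for the job in service at time $r$, we obtain

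$$s-r\le\frac d{n_k}\sum_lm_ln_l+c\eta.$$

By (5.5), $d\ge(1+\kappa)\lambda_k(s-r)-c\eta$. Thus $g_k(s)\ge g_k(r)-c\eta$.

*Step 2: no class falls far behind.* Let $a_k=\sup_{s\le t}g_k(s)^-$. At a time $u\le t$ when $k$ is not due, either $g_k(u)\ge0$ or $Z_k(u)=0$. In both cases, using (A.3) in the second,

$$g_k(u)\ge-(P_0'a)_k-\eta.$$

Given $s\le t$, let $r$ be the supremum of such times in $[0,s]$. Time zero is one of them. The same bound holds at $r$, because $g_k$ has only upward jumps. Step 1 now gives $a\le P_0'a+c\eta e$. Since $(I-P_0')^{-1}\ge0$, it follows that $a\le c\eta e$.

If $x(t)=0$, then (A.3) gives

$$\hat Z(t)\le(I-P_0')^{-1}\hat Z(t)=-g(t)+(I-P_0')^{-1}\zeta(t)\le c\eta e.$$

This proves (a).

*Step 3: no class gets far ahead.* Let $\tau$ be the first time at which rule 3 starts a job of a class $k$ with $x_k(\tau)>0$, or $\infty$ if there is none. Suppose that $t\le\tau$, and now let $a_k=\sup_{s\le t}g_k(s)^+$.

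For $s\le t$ with $D_k(s)\ge1$, let $r<s$ be the starting time of the last class-$k$ job completed by time $s$. Then $g_k(s)\le g_k(r)+1$. If that job was started by rule 1, then $g_k(r)<0$. If it was started by rule 3, then $x_k(r)=0$, and (A.3) gives $g_k(r)\le(P_0'a)_k+\eta$. As before, $a\le c\eta e$. Together with Step 2 and (A.3), this shows that

$$|\hat Z(t)-x(t)|\le c\,\eta_x(t)\qquad(t\le\tau).\tag{A.4}$$

*Step 4: the reserves do not run out.* For $s\le t\le\tau$, identity (2.2) gives $V_j(t)\ge V_j(s)-\varepsilon_j(t-s)-c\eta$. By (5.4) and (A.4), $V_j(s)\ge(Bx(s))_j-c\eta$. Hence

$$V_j(t)\ge v_j(t)-c\,\eta_x(t)\qquad(t\le\tau).\tag{A.5}$$

Suppose that $\tau\le H$, and let $i$ be the station at which rule 3 is used at time $\tau$. This station is occupied in $x(\tau)$, and its reserve is empty. So (5.4) and (A.4) give $V_i(\tau)\le(Bx(\tau))_i+c\eta_x(\tau)$. With (A.5), this contradicts the hypothesis of (b) if $c_0$ is large enough. Thus $\tau>H$, and (A.5) proves (b). ∎

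**Proof of Lemma 5.** By Lemma 1, take a ratchet that vanishes on the reserves. Let $\mathcal S=\{i:w_i>0\}$. For $j\in\mathcal S$, the state $z^j$ is nonzero and occupies only stations in $\mathcal S\setminus\{j\}$. In particular $|\mathcal S|\ge2$.

The policy has three stages, of lengths $t_1=h_1n$, $\ell n$ and $\ell n$, so that $h=h_1+2\ell$. The constants $C_1,\dots,C_4$ and $\ell$ below depend on neither $a$ nor $h_1$. After them we choose $a$, then $h_1$, and finally $n_0$.

Let $F$ be the event $\{|Y(hn)|<\sqrt n\}$. We show that $F$ is contained in four exceptional events, each of probability at most $1/8$. We use $\varepsilon hn\le\sqrt n$ throughout. We also use that $\eta$ at a time of order $n$ is of order $\sqrt n$ in probability, uniformly over policies. This follows from Kolmogorov's inequality and the bound $S_k(D_k(t))\le2t$.

*Stage 1: wait.* Use any non-idling policy until time $t_1$. Outside a first exceptional event, $\eta(t_1)\le n$. On $F$, equations (2.1) and (2.2) then give

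$$|V(t_1)|,\quad|Z(t_1)|,\quad|D(t_1)-\lambda t_1|\ \le\ C_1n.$$

Let $d_k=\lfloor\lambda_kt_1\rfloor$, and define

$$V^\circ=V(0)+B\Big(A(t_1)-\alpha t_1+\sum_k\big(\Phi^k(d_k)-d_kP_{k\cdot}'\big)\Big)+C\big(S(d)-Md\big),$$

where $S(d)=(S_k(d_k))_k$. Apply Kolmogorov's inequality to the indices within $C_1n+2$ of $d_k$. Outside a second exceptional event, (2.2) gives $|V(t_1)-V^\circ|\le C_2\sqrt n$ on $F$.

The variable $S_{k_i}(d_{k_i})$ enters only coordinate $i$ of $V^\circ$ and is independent of all the other terms. It has a gamma distribution with density at most $c/\sqrt{h_1n}$. So, for distinct $i,j\in\mathcal S$ and $u>0$,

$$\mathbb P\big(|V_i^\circ/w_i-V_j^\circ/w_j|\le u\sqrt n\big)=O\big(u/\sqrt{h_1}\big).$$

Given $a$, we can therefore choose $h_1$ so that, on $F$ and outside a third exceptional event, the ratios $V_i(t_1)/w_i$, $i\in\mathcal S$, are at least $2a\sqrt n$ apart.

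Let $j$ have the smallest ratio, and put $y=V_j(t_1)/w_j+a\sqrt n$. Then

$$V_i(t_1)\ge(y+a\sqrt n)\,w_i\qquad(i\in\mathcal S\setminus\{j\}),\tag{A.6}$$

and $y\le(C_1/w_j+1)n$ once $n\ge a^2$. If $|V(t_1)|$ or $|Z(t_1)|$ exceeds $C_1n$, the policy simply continues as in Stage 1.

*Stages 2 and 3: clear, then starve station $j$.* In Stage 2, track the plan that moves linearly from $\hat Z(t_1)$ to zero. In Stage 3, track the plan that moves linearly from zero to $yz^j$. Both are plans if $\ell$ is large in terms of $C_1$ and the ratchet. At the start of each stage we preempt the jobs in service and reset the clock and the counters. By the memoryless property, each stage has fresh primitives.

By Lemma 4(a), the transit queues left after Stage 2 are at most $c_0$ times that stage's error $\eta_x$. Hence, outside a fourth exceptional event, $\eta_x\le C_3\sqrt n$ in both stages. On $F$, identity (2.2) then gives

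$$|V(t)-V(t_1)|\le C_4\sqrt n\qquad(t_1\le t\le hn).\tag{A.7}$$

During Stage 3, an occupied station $i$ of the plan lies in $\mathcal S\setminus\{j\}$ and has $(Bx)_i\le yw_i$. By (A.6) and (A.7),

$$v_i-(Bx)_i\ge(aw_i-C_4-1)\sqrt n.$$

Choose $a$ so that $aw_i>c_0C_3+C_4+1$ for all $i\in\mathcal S$. Lemma 4(b) then applies and gives

$$V_j(hn)\ge yw_j-c_0C_3\sqrt n>V_j(t_1)+C_4\sqrt n.$$

This contradicts (A.7). So $F$ is contained in the four exceptional events, and $\mathbb P(F)\le1/2$. ∎
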